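# Set-indexed Brownian bridges and a converse to Kolmogorov's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find all classes of sets for which the Kolmogorov–Smirnov statistic is asymptotically distribution free. On any sample space they are one-dimensional: up to closure and complements, such a class consists of the sets with at most $k$ boundary points on the scale of one scalar function of the observation. Thus the only possible limit laws are those of Kolmogorov and Kuiper and their higher order analogues. A statistic of this kind that is distribution free in the limit is so for every sample size.

It follows that in $\mathbb R^d$, $d\ge2$, no translation invariant class gives a test that is both consistent and asymptotically distribution free. We also show that the classification is stable: if the limit laws of a Vapnik–Chervonenkis class are close enough to each other, they coincide.

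## 1. Introduction

Given independent observations $X_1,\dots,X_n$ in $\mathbb R^d$ with distribution $F$ and empirical distribution $F_n$, put $v_{nF}=\sqrt n\,(F_n-F)$. Every class $\mathcal C$ of Borel sets defines a Kolmogorov–Smirnov statistic
$$D_{nF}=\sup_{C\in\mathcal C}|v_{nF}(C)|.$$
For half-lines in $\mathbb R$ its law is the same for all continuous $F$ [11], and this is also true for intervals [13]. For quadrants in the plane it is false, as Simpson [18] observed in 1951.

Two remedies have been developed since. One keeps the class and calibrates the test by resampling [1, 2]. The other lets the statistic depend on $F$ in a more elaborate way. To this group belong Rosenblatt's transformation [16], the scanning innovations of Khmaladze [9], the minimum volume sets of Polonik [15], and the unitary transformations of Khmaladze [10]. The last of these maps an $F$-Brownian bridge onto a standard one, and gives a unified theory of distribution free testing in $\mathbb R^d$.

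Both remedies leave a basic question unanswered. Is anything of the kind necessary, or were quadrants merely the wrong sets? A single well chosen class would need neither resampling nor transformation.

In this paper we answer the question completely, by listing all classes that work. We make no assumption on the shape of the sets or on the size of the class. The following consequence of Theorem 2 gives a first idea of the result.

**Proposition 1.** *Let $\mathcal C$ be a countable class of Borel sets in $\mathbb R^d$ whose closure under local convergence in measure is translation invariant. Suppose that $D_{nF}$ has the same limit law for all $F$ with a smooth positive density. Then there is a linear form $\ell$ such that every $C\in\mathcal C$ coincides a.e. with a set $\{x:\ell(x)\in A\}$.*

For $d\ge2$ such a test sees only one projection of the data, and so it is inconsistent.

In general, the admissible classes are obtained by mapping the sample space to $[0,1]$ and taking all sets with at most $k$ boundary points. On the line the resulting statistics are known. They are closely related to the higher order Kuiper metrics of Davies and Kovac [5], and are studied as tests of fit in [12]. That they are distribution free is elementary; the new statement is that there are no others.

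The closest converse we know of is due to Birnbaum and Rubin [3], who characterized the strongly distribution free statistics on the line. There the order is given in advance, and the assumption concerns distributions under alternatives. Here we assume only that one real random variable has a fixed null limit law, and the order has to be discovered. Approximate distribution freeness has also been proposed in practice [14]. Theorem 4 shows that it cannot hold with arbitrarily high accuracy unless it is exact.

Section 2 reduces the problem to Brownian bridges on finitely many intervals. The reduction uses Ramsey's theorem in the manner of the spreading models of Brunel and Sucheston [4]. Section 3.1 extracts three necessary conditions from the law of the supremum, using the change of measure of [6, 17] and the density of the Brownian range [7]. Section 3.2 shows that these conditions force a linear order. The main theorem is proved in Section 3.3 and its stable form in Section 3.4. Section 4 contains examples.

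## 2. Preliminaries: Brownian bridges on several intervals

Let $\lambda$ be a probability measure on a measurable space $\mathcal X$. The hypothetical distributions are those with $F\ll\lambda$; in $\mathbb R^d$ we take $\lambda$ equivalent to Lebesgue measure. The class $\mathcal C$ is countable. The usual geometric classes have countable subclasses that give a.s. the same statistic.

It is convenient to replace sets by signs. Put
$$\Phi=\{\pm1\}\cup\{\pm(2I_C-1):C\in\mathcal C\},\qquad M_F=\sup_{\phi\in\Phi}v_F(\phi),$$
where $v_F$ is the function-parametric $F$-Brownian bridge. Note that $\sup_\Phi v_{nF}=2D_{nF}$.

Let $u$ be the standard Brownian bridge on $[0,1]$. Write $u(f)=\int f\,du$ and $m(f)=\int f\,dt$, and let $\|\cdot\|$ be the norm of $L_1[0,1]$. For functions with values $\pm1$,
$$Eu(f)u(g)=1-\|f-g\|-m(f)m(g).\tag{1}$$
Let $\mathcal G_k$ be the set of $\pm1$-valued step functions with at most $k$ sign changes. It is compact in $L_1$. Put
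$$V_k=\sup_{f\in\mathcal G_k}u(f).$$
Then $V_1/2$ has Kolmogorov's law and $V_2/2$ has Kuiper's.

**Lemma 1.** *Let $\mathcal A\subset\mathcal G_K$ be closed, and let $f_0\in\mathcal G_K\setminus\mathcal A$ be non-constant. Then $u(f_0)>\sup_{\mathcal A}u$ with positive probability.*

*Proof.* Add to $du$ the drift $t(f_0-m(f_0))$. This increases $u(f_0)-u(f)$ by at least $t(1-|m(f_0)|)\|f_0-f\|$, so for large $t$ the event becomes likely. By the Cameron–Martin theorem the shifted law is equivalent to the original one. ∎

Consequently, two nested closed subsets of $\mathcal G_K$ that contain $\pm1$ are equal if their suprema have the same law. In particular the laws of $V_0,V_1,\dots$ are distinct.

Now divide $[0,1]$ into intervals $I_1,\dots,I_N$ of lengths $p=(p_1,\dots,p_N)$. Permuting the intervals, or reversing some of them, does not change the law of the increments of $u$. So we regard them as separate objects, each with two ends.

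A *word* is a tuple $w=(w_1,\dots,w_N)$ of non-empty alternating sequences of signs. A step function *spells* $w$ if its successive values on $I_i$ form $w_i$, for each $i$. Sign changes inside the intervals are called *cuts*. Changes between two intervals are not counted as cuts.

A *scheme* $\mathcal W$ is a finite set of words that contains the constant word and is closed under two operations: change of sign, and replacement of one $w_i$ by a non-empty alternating subsequence. The functions spelling its words form a closed set $\mathcal A(\mathcal W,p)$. Let $M(\mathcal W,p)$ be the supremum of $u$ over this set. We call the scheme *distribution free* if the law of $M(\mathcal W,p)$ does not depend on $p$.

Deleting some intervals gives a *subscheme*. Letting their lengths tend to zero shows that a subscheme of a distribution free scheme is distribution free, with the same law. A scheme on one interval is just some $\mathcal G_k$. Hence the law of a distribution free scheme is that of some $V_k$, and each of its intervals carries a word with $k$ cuts. We call $k$ its *order*.

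The obvious example is the *$k$-line*. Place the intervals in a row, each with some orientation, and take all words whose concatenation has at most $k$ sign changes.

We next show that every Vapnik–Chervonenkis (VC) class produces schemes. We use the following standard facts [19, Sections 2.2, 2.5, 2.6]. If $\Phi$ has finite VC dimension, the covering numbers of $\Phi$ and of the products $\{\phi\psi\}$ in $L_2(G)$ are polynomial in the inverse radius, uniformly in the probability measure $G$. Dudley's entropy bound therefore applies uniformly, and $\Phi$ is a Donsker class for every $F$.

The *trace* of a tuple $y=(y_1,\dots,y_l)$ is the set $\{(\phi(y_j))_j:\phi\in\Phi\}$. Call a trace *typical* if the tuples having this trace form a set of positive $\lambda^l$-measure. Part (i) of the next lemma is essentially contained in [8].

**Lemma 2.** *Let $\Phi$ be a VC class, and put $\Delta(F,G)=\sup_{\phi,\psi\in\Phi}|\int\phi\psi\,d(F-G)|$. There are a constant $C$ and an increasing function $\omega$, with $\omega(0+)=0$, such that the following holds.*

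*(i) The Lévy distance between the laws of $M_F$ and $M_G$ is at most $\omega(\Delta(F,G))$.*

*(ii) If $y$ has a typical trace and $G_y=\sum q_j\delta_{y_j}$ is a probability measure, then the law of $M_{G_y}$ is within $\omega(C\max\sqrt{q_j})$ of the law of $M_F$ for some $F\ll\lambda$.*

*Proof.* (i) Take an $\eta$-net of $\Phi$ in $L_2((F+G)/2)$, of cardinality bounded in terms of $\eta$. By the entropy bound, passing to the net changes both suprema by amounts whose means tend to zero with $\eta$, uniformly in $F$ and $G$. On the net the two covariance matrices differ entrywise by at most $3\Delta(F,G)$.

(ii) The law of $M_{G_y}$ depends only on the trace and the weights. A set of positive product measure fills more than half of some measurable rectangle. So there are sets $B_j$ such that independent points $Y_j\sim\lambda(\cdot\,|B_j)$ have the given trace with probability greater than $1/2$.

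Put $F=\sum q_j\lambda(\cdot\,|B_j)$. Symmetrization and the entropy bound give $E\Delta(F,G_Y)\le C'(\sum q_j^2)^{1/2}$. Hence some realization has the given trace and satisfies $\Delta(F,G_Y)\le2C'\max\sqrt{q_j}$. Now apply (i). ∎

**Lemma 3.** *Let $\Phi$ have VC dimension at most $h$, and let $A_1,\dots,A_N$ be disjoint sets of positive measure. There is a scheme $\mathcal W$, with at most $2h$ cuts in each interval, such that:*

*(i) for each $p$, the law of $M(\mathcal W,p)$ is a weak limit of laws of $M_F$ with $F\ll\lambda$;*

*(ii) if $\phi\in\Phi$ is constant on each $A_i$, its values form a word of $\mathcal W$;*

*(iii) each word without cuts equals $(\phi(y_1),\dots,\phi(y_N))$ for some $\phi\in\Phi$ and $y_i\in A_i$.*

*Proof.* Draw independent points $y_{ij}\sim\lambda(\cdot\,|A_i)$, $j\ge1$. Fix a realization in which $y_{ij}\in A_i$ and all finite subarrays have typical traces; this holds almost surely.

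Given $\mathbf l=(l_1,\dots,l_N)$ and an increasing sequence of $\sum l_i$ column indices, use the first $l_1$ indices in row 1, the next $l_2$ in row 2, and so on. Colour the sequence by the trace of these points. By Ramsey's theorem and a diagonal argument, we can pass to a subsequence of columns along which, for each $\mathbf l$, all sufficiently late choices have the same trace $\mathcal T_{\mathbf l}$.

Deleting entries from an element of $\mathcal T_{\mathbf l}$ gives an element of the corresponding smaller trace. An alternating sequence of length $2h+2$ contains every sequence of length $h+1$. Since no $h+1$ points are shattered, each row of each element has at most $2h$ sign changes.

Put a word in $\mathcal W$ if, for every $R$, repeating each of its letters $R$ times gives an element of the corresponding trace. This is a scheme, and (ii) and (iii) hold.

For (i), take all $l_i=l$ and give weight $p_i/l$ to the points of row $i$. Then $M_{G_y}$ has the law of the maximum of $u$ over the step functions that $\mathcal T_{\mathbf l}$ defines on the grid dividing each $I_i$ into $l$ equal cells. These include all members of $\mathcal A(\mathcal W,p)$ whose cuts lie on the grid.

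Conversely, choose one $R$ at which the definition of $\mathcal W$ fails for each of the finitely many excluded words with at most $2h$ cuts per interval. For large $l$, deleting all runs shorter than $R$ from an element of $\mathcal T_{\mathbf l}$ leaves a sequence that spells a word of $\mathcal W$. So each of our step functions differs from a member of $\mathcal A(\mathcal W,p)$ on a bounded number of cells. By continuity of $u$ the maxima converge to $M(\mathcal W,p)$ as $l\to\infty$. Lemma 2(ii) completes the proof. ∎

## 3. The main result and its corollaries

**Theorem 2.** *Let $\mathcal F$ be dense, in total variation, among the distributions $F\ll\lambda$. The following are equivalent.*

*(i) As $n\to\infty$, $D_{nF}$ converges in distribution to a finite limit whose law is the same for all $F\in\mathcal F$.*

*(ii) Either every $C\in\mathcal C$ has $\lambda$-measure $0$ or $1$, or there are an integer $k\ge1$ and a measurable $T:\mathcal X\to[0,1]$, uniformly distributed under $\lambda$, such that the closure of $\Phi$ in $L_1(\lambda)$ is*
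$$\{g\circ T:\ g\in\mathcal G_k\}.$$

*In the latter case the law of $D_{nF}$ is the same for all $F\ll\lambda$, for every $n$, and the limit is $V_k/2$.*

The main step is to show that every distribution free scheme is a line. For this we look at large values of the supremum, at small values, and at the effect of one short interval.

### 3.1. Three properties of distribution free schemes

Call $p$ *generic* if none of the sums $\pm p_1\pm\dots\pm p_N$ vanishes. The functions spelling a word $w$ with $\kappa\ge1$ cuts form a convex polytope in $\mathbb R^\kappa$, with the positions of the cuts as coordinates. On it $m$ is affine. Let $\sigma_w(p)$ be the density at $0$ of the image of Lebesgue measure under $m$.

Suppose that $p_1>1/2$, and that $w_1$ has $a$ pluses and $b$ minuses. If $ab=0$, then $\sigma_w(p)=0$. Otherwise, integrating out the cuts in $I_1$ gives
$$\sigma_w(p)=\frac12\int\frac{(\frac12-P)^{a-1}(\frac12-Q)^{b-1}}{(a-1)!\,(b-1)!}.\tag{2}$$
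Here the integral is over the positions of the cuts outside $I_1$, if there are any. The quantities $P$ and $Q$ are the lengths of the positive and negative sets outside $I_1$. Any interval can play the role of $I_1$, so every word with a cut has $\sigma_w(p)>0$ for some generic $p$.

**Lemma 4.** *In a distribution free scheme of order $k\ge1$, no word has more than $k$ cuts. For generic $p$,*
$$\sum_{w\text{ with }k\text{ cuts}}\sigma_w(p)=\sigma_k,$$
*where $\sigma_k>0$ depends only on $k$.*

*Proof.* Let $\kappa\ge1$ be the largest number of cuts in a word of an arbitrary scheme, and let $\sigma(p)$ be the sum of $\sigma_w(p)$ over its words with $\kappa$ cuts. We show that, for generic $p$ and $x\to\infty$,
$$Ee^{xM(\mathcal W,p)}=(c_\kappa\sigma(p)+o(1))\,x^{2\kappa-1}e^{x^2/2},\tag{3}$$
where $c_\kappa>0$ depends only on $\kappa$. Comparison with the scheme on one interval then gives the lemma.

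Cover the polytopes by cubes of side $x^{-2}$. For $f$ in such a cube $\mathcal Q$,
$$E\sup_{\mathcal Q}e^{xu}\le Ce^{x^2(1-m(f)^2)/2}.$$
Indeed, tilt the measure by $e^{xu(f)}$. By (1), this shifts $x(u(g)-u(f))$ by $O(1)$ on $\mathcal Q$. What remains is bounded by $2x$ times a sum of oscillations of $u$ over intervals of length $x^{-2}$, and so has bounded exponential moments.

Summing over cubes shows that words with fewer than $\kappa$ cuts contribute $o(x^{2\kappa-1}e^{x^2/2})$. For words without cuts this uses genericity.

Next consider functions with $\kappa$ cuts that have a run shorter than $\eta$ inside some interval. If some cut does not bound that run, its length and $m$ are independent affine functions of the cuts. If all cuts bound it, then $m$ stays away from $0$ for small $\eta$, again by genericity. So these functions contribute $O(\eta)x^{2\kappa-1}e^{x^2/2}$, and their share of $\sigma(p)$ is $O(\eta)$.

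Let $\mathcal A$ be the set of the remaining functions with $\kappa$ cuts. It is a finite disjoint union of compact polytopes, on which $|m|\le1-2\eta$. Multiply and divide $\sup_{\mathcal A}e^{xu}$ by $\int_{\mathcal A}e^{xu(f)}df$, and apply the Cameron–Martin formula under the integral sign. This gives
$$E\sup_{\mathcal A}e^{xu}=\int_{\mathcal A}e^{x^2(1-m(f)^2)/2}\,ER_f\,df,\qquad R_f=\frac{\sup_{\mathcal A}e^{Z_f}}{\int_{\mathcal A}e^{Z_f(g)}dg},$$
where
$$Z_f(g)=xu(g-f)-x^2\big[\|g-f\|+m(f)m(g-f)\big].$$

The mean of $Z_f(g)$ is at most $-2\eta x^2\|g-f\|$, and its variance is at most $2x^2\|g-f\|$. Within a polytope $\|g-f\|$ is comparable to the Euclidean distance, and different polytopes are a positive distance apart. Thus there are $O(j^\kappa)$ cubes at distance about $jx^{-2}$ from $f$. On each of them $\sup Z_f>-cj$ has probability at most $Ce^{-cj}$, with constants depending on $\eta$.

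Bound the denominator of $R_f$ below by the integral over an $x^{-2}$-neighbourhood of the maximizer. The maximizer lies in a cube where $\sup Z_f\ge0$, and the oscillations of $Z_f$ on such neighbourhoods have bounded exponential moments. It follows that $x^{-2\kappa}R_f$ is bounded in $L_2$, uniformly in $f$. The same estimates show that distant cubes are negligible in both numerator and denominator.

Now let $f$ approach an interior point of $\mathcal A$ with $m=0$, and move its cuts by $s_j/x^2$. Then $Z_f$ converges in distribution, locally uniformly, to $\sum_j(2W_j(s_j)-2|s_j|)$, with independent two-sided Brownian motions $W_j$. Hence $x^{-2\kappa}ER_f\to H^\kappa$, where
$$H=E\,\frac{\sup_s e^{2W(s)-2|s|}}{\int e^{2W(s)-2|s|}\,ds}\in(0,\infty).$$
Dominated convergence, followed by $\eta\to0$, gives (3) with $c_\kappa=\sqrt{2\pi}\,H^\kappa$. ∎

For a word $w$, let $e(w)\in\{\pm1\}^{2N}$ list its values at the $2N$ ends. Let $S$ be a non-empty set of intervals. Denote by $E_S$ the linear span of the constant vector $\mathbf 1$ and of the vectors $e(w)$, where $w$ has $k$ cuts, all in intervals of $S$.

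**Lemma 5.** *In a distribution free scheme of order $k\ge1$, we have $\dim E_S\le|S|$ if $k$ is even, and $\dim E_S\le|S|+1$ if $k$ is odd.*

*Proof.* Put $\rho=\dim E_S$, and let $\varepsilon$ be small. Give length $\varepsilon^2$ to each interval outside $S$, and share the remaining length equally among the intervals of $S$. Divide each of the latter into $k+1$ equal pieces. There are $L=(k+1)|S|$ pieces, of a common length $\theta$, and $L\theta=1-O(\varepsilon^2)$.

Build $u$ from independent Brownian motions on the pieces and on the short intervals, conditioned on zero total increment. On piece $j$, let $r_j$ be the range. Let $\alpha_j$ and $\beta_j$ be the initial and final values, measured from the middle of the range. Let $\zeta_i$ be the increments on the short intervals, and let $\xi$ be the vector with coordinates $-\alpha_j,\beta_j,\zeta_i$. The conditioning is $\langle\mathbf1,\xi\rangle=0$.

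Take a word with $k$ cuts in $S$, and place the cuts in distinct pieces, forming a set $J$. Let $\tilde e$ list the resulting values at both ends of each piece and on the short intervals. Maximizing over the positions of the cuts within their pieces gives $\sum_Jr_j+\langle\tilde e,\xi\rangle$. The opposite word is also available, so $M(\mathcal W,p)<\varepsilon$ implies
$$\sum_{j\in J}r_j+|\langle\tilde e,\xi\rangle|<\varepsilon.\tag{4}$$

The vectors $\tilde e$, together with $\mathbf1$, span a space of dimension at least $\rho+L-|S|$. Indeed, forgetting the inner ends of the pieces maps this space onto a copy of $E_S$. For each of the $L-|S|$ junctions between pieces of one interval, the kernel contains a non-zero vector supported at that junction. To obtain it, take a word with all $k$ cuts in that interval and move one cut across the junction.

The transition density of Brownian motion killed outside a band of width $r$ is
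$$\frac2r\sum_{l\ge1}e^{-l^2\pi^2\theta/(2r^2)}\sin\frac{l\pi s}r\,\sin\frac{l\pi t}r,$$
where $s$ and $t$ are measured from the lower barrier. Up to a constant factor, the density of $(r_j,\alpha_j,\beta_j)$ is its mixed derivative with respect to the two barriers. For $r<\varepsilon$ this is at most
$$Cr^{-7}e^{-\pi^2\theta/(2r^2)}\le C\varepsilon^{-7}e^{-(\pi^2\theta/2-\varepsilon^2)/r^2}.$$

Put $r_j=\varepsilon/k-\varepsilon^3y_j$. By convexity, $r_j^{-2}\ge k^2\varepsilon^{-2}+2k^3y_j$. So the product of the $L$ densities is at most
$$C\varepsilon^{-7L}e^{-\pi^2k^2/(2\varepsilon^2)}e^{-b\sum y_j},$$
with $b>0$ bounded away from zero.

By (4), any $k$ of the $k+1$ numbers $y_j$ belonging to one interval have a positive sum. If $Y$ is the sum of all $k+1$, it follows that $Y>0$, that $y_j<Y$, and hence that $|y_j|\le kY$. Therefore $e^{-b\sum y_j}$ is integrable over the admissible $y$ against any power of $\sum|y_j|$.

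Fix $y$ and integrate over the hyperplane $\langle\mathbf1,\xi\rangle=0$. The $\alpha_j$ and $\beta_j$ are bounded by $\varepsilon$, and the $\zeta_i$ have $N(0,\varepsilon^2)$ densities. Rescaling by $\varepsilon$ thus gives a factor $\varepsilon^{2L-1}$. By (4), $\rho+L-|S|-1$ independent linear forms on the hyperplane are bounded by $\varepsilon^3\sum|y_j|$. Each of them gives a further factor $C\varepsilon^2\sum|y_j|$. Finally, $dr=\varepsilon^{3L}dy$. Collecting the powers,
$$P(V_k<\varepsilon)\le C\varepsilon^{2(\rho-|S|)-3}e^{-\pi^2k^2/(2\varepsilon^2)}.\tag{5}$$

On the other hand, $V_k\le2k\sup|u|$, and for even $k$ also $V_k\le k(\sup u-\inf u)$. The laws of Kolmogorov and Kuiper satisfy, as $y\to0$,
$$P(\sup|u|<y)\sim\sqrt{2\pi}\,y^{-1}e^{-\pi^2/(8y^2)},$$
$$P(\sup u-\inf u<y)\sim\sqrt{2\pi}\,\pi^2y^{-3}e^{-\pi^2/(2y^2)}.$$
So the exponent of $\varepsilon$ in (5) is at most $-1$, and for even $k$ it is at most $-3$. ∎

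The third property rules out a line with a piece of reversed sign inserted in it.

**Lemma 6.** *Let $\mathcal W$ be a scheme on three intervals whose subscheme on $I_1,I_2$ is a $k$-line, $k\ge1$. Suppose that every word with $k$ cuts in $I_1\cup I_2$ is constant on $I_3$, with the value opposite to its value at the junction of $I_1$ and $I_2$. Then $\mathcal W$ is not distribution free.*

*Proof.* Suppose it is. Divide $[0,1]$ into cells $J_i$ of length $c$. For an inner cell, let $I_3=J_i$, and let $I_1,I_2$ be the parts of $[0,1]$ on its two sides. Put $s=1-2I_{J_i}$. If $f\in\mathcal G_k$ is constant on $J_i$, then $fs\in\mathcal A(\mathcal W,p)$.

Multiplication by $s$ preserves white noise. Hence $V=V_k$ is stochastically at least as large as the supremum of $|\int f\,dW|$ over these $f$, where $W$ is Brownian motion conditioned on $\int s\,dW=0$.

Write $W(t)=u(t)+\tau t$, with $\tau$ standard normal and independent of $u$. The condition says that $\tau$ equals
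$$\tau_i=\frac{2u(I_{J_i})}{1-2c}.$$
Conditional expectations are obtained by substituting $\tau_i$ for $\tau$ and using the weight $e^{-\tau_i^2/2}/(1-2c)$.

Let $f^*$ be a measurable maximizer of $u$ on $\mathcal G_k$, and put $\mu=m(f^*)$. It is constant on all but at most $k$ cells. On an exceptional cell it can be made constant at a cost that is $o(1)$ in $L_2$, uniformly in the cell. Now average over $i$. The exceptional cells and the two end cells have total weight $O(c)$, so
$$EV^2\ge\frac1{1-2c}\,E\Big[c\sum_i(V+\tau_i\mu)^2e^{-\tau_i^2/2}\Big]-o(c).$$

As $c\to0$ we have $\sum\tau_i=0$, $\sum\tau_i^2\to4$ in every $L_r$, and $E|\tau_i|^r=O(c^{r/2})$. Using $e^{-x}\ge1-x$, we see that the right-hand side is at least
$$\frac{(1-2c)EV^2+4cE\mu^2}{1-2c}-o(c).$$
Thus $E\mu^2=0$. But by Lemma 1, $f^*$ lies with positive probability in any given neighbourhood of any non-constant member of $\mathcal G_k$, and some of these have $m\ne0$. This is a contradiction. ∎

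### 3.2. Recovering the order

**Proposition 3.** *A distribution free scheme of order $k$ is a $k$-line.*

*Proof.* The case $k=0$ is trivial. Let $k\ge1$, and write $E$ for $E_S$ when $S$ consists of all the intervals.

*Step 1: a sufficient condition.* It is enough to place the intervals in a row so that the vectors of a spanning set of $E$ take equal values at adjacent ends.

Indeed, every word with $k$ cuts then belongs to the $k$-line of this row. The scheme and the line both satisfy the identity of Lemma 4, and each word has $\sigma_w(p)>0$ for some generic $p$. So the scheme contains all words of the line that have $k$ cuts. By closedness, $\mathcal A(\mathcal W,p)\supset\mathcal G_k$, and Lemma 1 gives equality.

*Step 2: even order, $k=2\nu$.* By Lemma 5 with $S=\{I_i\}$, a word with all its $k$ cuts in $I_i$ has $e(w)=\pm\mathbf1$.

Consider the subscheme on $I_i,I_j$, with $p_j$ small. By (2), the words with all cuts in $I_i$ contribute a positive multiple of $(\frac12-p_j)^\nu$ to the sum in Lemma 4. Words with two or more cuts in $I_j$ contribute $O(p_j^2)$. The sum is constant, so some word has $k-1$ cuts in $I_i$ and one in $I_j$.

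Extend this word to the whole scheme, and call its vector of end values $e^{ij}$. This vector has opposite values at the two ends of $I_i$, and at those of $I_j$. It is constant on every other interval.

For $j\ge2$, let $\chi_j\in\{0,1\}^{2N}$ mark the ends at which $e^{1j}$ agrees with its value at the right end of $I_1$. The $N$ vectors $\mathbf1,\chi_2,\dots,\chi_N$ are independent, so by Lemma 5 they span $E$.

For distinct $i,j\ge2$, let $\chi$ mark the ends at which $e^{ij}$ differs from its value on $I_1$. Expand $\chi$ in this basis. Comparing the values at the left end of $I_1$, and the differences between the two ends of each interval, gives $\chi=\pm(\chi_i-\chi_j)$. Since $\chi\ge0$, the sets marked by $\chi_i$ and $\chi_j$ are nested.

Renumber so that $\chi_2\le\dots\le\chi_N$. Then $\chi_j$ marks the right end of $I_1$, both ends of $I_2,\dots,I_{j-1}$, and one end of $I_j$, which we call its left end. It marks nothing else. Step 1 applies to the row $I_1,\dots,I_N$.

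*Step 3: odd order.* Let $e^i$ be the vector of end values of a word with $k$ cuts in $I_i$. It has opposite values at the two ends of $I_i$ and is constant on each other interval. The vectors $\mathbf1$ and $e^i$, $I_i\in S$, are independent, so by Lemma 5 they span $E_S$.

Say that $I_j$ is *attached* to the end of $I_i$ at which $e^i$ has the same value as on $I_j$. Say that $I_i$ *separates* two intervals if they are attached to different ends of it. For two intervals, join the ends to which each attaches the other. Step 1 then shows that every subscheme on two intervals is a line.

We claim that among any three intervals exactly one separates the other two. We work in the subscheme on $I_1,I_2,I_3$.

Suppose that both $I_1$ and $I_2$ separate. A word with $k$ cuts in $I_1\cup I_2$ has an odd number of cuts in exactly one of them. Its vector of end values lies in the span of $\mathbf1,e^1,e^2$, and so equals $\pm e^1$ or $\pm e^2$. Its value on $I_3$ is then opposite to its value at the junction of $I_1$ and $I_2$. This contradicts Lemma 6.

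Suppose next that none separates. Each interval then has an inner end to which both others are attached. The vectors $e^i$, and therefore all words with $k$ cuts, take equal values at the three inner ends. Let $\sigma'(p)$ be the sum of $\sigma_w(p)$ over all possible words with $k$ cuts that have this property. Lemma 4 gives $\sigma'(p)\ge\sigma_k$ for generic $p$.

For $k=1$ this is false, because $\sigma'(\frac13,\frac13,\frac13)=0$. Let $k=2\nu+1$ with $\nu\ge1$, and let $p_1>1/2$. By (2), $\sigma'$ is a polynomial in $p_2,p_3$. It equals $\sigma_k=4^{-\nu}/(\nu!)^2$ when $p_2=0$ or $p_3=0$, since we then have a line. Formula (2) gives the following contributions to the coefficient of $p_2p_3$.

| Cuts outside $I_1$ | Contribution |
|---|---|
| none | $4\nu(\nu-1)\sigma_k$ |
| one in $I_2$ | $-4\nu^2\sigma_k$ |
| one in $I_3$ | $-4\nu^2\sigma_k$ |
| one in each | $4\nu^2\sigma_k$ |

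Other words do not contribute. The total is $-4\nu\sigma_k$, so $\sigma'<\sigma_k$ for small positive $p_2,p_3$. This contradiction proves the claim.

It remains to build the row. Choose an end of some interval $I_i$ with as few intervals attached to it as possible. If $I_j$ were attached there, the claim would show that the end of $I_j$ away from $I_i$ has fewer. So nothing is attached to this end. Call this interval $I_1$; it separates no pair.

Put $I_1$ first, and put $I_i$ before $I_j$ if $I_i$ separates $I_1$ and $I_j$. By the claim, exactly one of the two orders holds for each pair. There is no cycle of length three, because in such a cycle each interval would separate the other two. We obtain a linear order in which every interval separates the earlier ones from the later ones. With the corresponding orientations, all $e^i$ take equal values at adjacent ends, and Step 1 applies. ∎

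### 3.3. From schemes to classes of sets

*Proof of Theorem 2.* Assume (i), and let $\mathcal L$ be the limit law of $2D_{nF}$.

We first show that $\Phi$ is a VC class outside a null set. By the central limit theorem, the maximum of $v_F$ over any finite subfamily of $\Phi$ is stochastically at most $\mathcal L$ for $F\in\mathcal F$. By continuity this holds for all $F\ll\lambda$.

Each finite subfamily divides $\mathcal X$ into atoms. Discard from $\mathcal X$ the countably many null atoms that arise in this way. If $l$ of the remaining points are shattered, then a finite subfamily realizes all sign patterns on $l$ disjoint sets $A_i$ of positive measure. Give each of these sets mass $1/l$. The maximum over the subfamily is then at least $\sum|v_F(A_i)|$, which tends to infinity in probability with $l$. Hence $l$ is bounded.

Thus $\Phi$ is a Donsker class, and $M_F$ has law $\mathcal L$ for $F\in\mathcal F$. By Lemma 2(i) this is true for all $F\ll\lambda$. All schemes given by Lemma 3 are therefore distribution free with law $\mathcal L$. So $\mathcal L$ is the law of some $V_k$. If $k=0$, every $\phi$ is constant a.e. Let $k\ge1$.

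Enumerate $\Phi=\{\phi_1,\phi_2,\dots\}$. Apply Lemma 3 to the atoms of $\phi_1,\dots,\phi_r$. By Proposition 3, these atoms can be ordered so that each of the $r$ functions has at most $k$ sign changes. Lay the atoms out in this order as subintervals of $[0,1]$, with lengths equal to their $\lambda$-measures. This gives $r$ members of $\mathcal G_k$ with the same joint law as $\phi_1,\dots,\phi_r$.

Let $r\to\infty$. By compactness of $\mathcal G_k$ and a diagonal argument, there are $g_j\in\mathcal G_k$ such that
$$(g_j)_{j\ge1}\text{ under Lebesgue measure has the law of }(\phi_j)_{j\ge1}\text{ under }\lambda.\tag{6}$$
Then $\sup_ju(g_j)$ has the law of $M_\lambda$, which is that of $V_k$. By Lemma 1, the $g_j$ are dense in $\mathcal G_k$.

In particular the $g_j$ generate the Borel sets up to null sets. So $t=\Psi((g_j(t))_j)$ a.e. for some Borel function $\Psi$ with values in $[0,1]$. Put $T=\Psi((\phi_j)_j)$. By (6), $T$ is uniform under $\lambda$ and $\phi_j=g_j\circ T$ a.e. This proves (ii).

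Conversely, assume (ii) with $k\ge1$; the other case is trivial. Then $\phi_j=g_j\circ T$ a.e., with $g_j$ dense in $\mathcal G_k$. Under $F\ll\lambda$ the variable $T$ has a continuous distribution function.

A function with exactly $k$ sign changes is a limit of $g_j$ whose points of change converge to its own. It follows that $2D_{nF}$ is a.s. the supremum of the empirical process of $T(X_1),\dots,T(X_n)$ over the members of $\mathcal G_k$ that do not change sign at a sample point. The probability integral transformation shows that its law does not depend on $F$. Donsker's theorem gives the limit. ∎

**Remark.** The proof of (i) ⇒ (ii) uses only the Gaussian limit. The same classification therefore holds for the two-sample statistic.

*Proof of Proposition 1.* Apply Theorem 2, and leave aside the trivial case. Let $\psi$ be the convolution of some $\phi\in\Phi$ with a smooth compactly supported probability density. It is an average of translates of $\phi$. Hence $\psi=g\circ T$ a.e., where $g$ is an average of members of $\mathcal G_k$ and so has bounded variation.

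Take two such functions. For a.e. $x$, the point $(\psi_1(x),\psi_2(x))$ lies on a fixed rectifiable curve, which has area zero. This is impossible if the two gradients are independent at some point, since the preimage of a null set under a submersion is null.

Translates of $\psi_2$ have the same form as $\psi_2$. So $\nabla\psi_1(x)$ and $\nabla\psi_2(y)$ are linearly dependent for all $x$ and $y$. Thus all these convolutions are functions of one linear form. Letting the density shrink to a point mass gives the same for each $\phi$. ∎

### 3.4. Stability

The obstructions found above live on finitely many intervals. This gives a gap between distribution free classes and all others.

**Theorem 4.** *For every $h$ there is $\delta_h>0$ with the following property. If $\Phi$ has VC dimension at most $h$, and the laws of $M_F$, $F\ll\lambda$, are all within Lévy distance $\delta_h$ of each other, then condition (ii) of Theorem 2 holds. In particular, these laws coincide.*

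*Proof.* Put $K=4h+3$. Call a scheme *small* if it has at most $K$ intervals and at most $K$ cuts in each. There are finitely many small schemes. Choose $\delta_h$ less than the diameter of the set of laws of each small scheme that is not distribution free. Choose it also less than the distances between the laws of $V_0,\dots,V_K$.

Then all small subschemes of the schemes in Lemma 3 are distribution free, of one order $k\le2h$. By Proposition 3 they are $k$-lines. If $k=0$, the subschemes on two intervals show that every $\phi$ is constant a.e. Let $k\ge1$.

Take a scheme from Lemma 3, on any number of intervals. The construction of the row in Proposition 3 needs only the claim about triples, for odd $k$, or the nesting of the $\chi_j$, for even $k$. Both can be checked on four intervals at a time, so the row exists.

For a small subscheme containing $I_1$, Step 1 of that proof applies to the induced row. So this subscheme is the $k$-line of the induced row. A word with more than $k$ sign changes in the full row would still have more than $k$ on some $k+2$ intervals together with $I_1$. This is impossible. Hence, exactly as before, we obtain $g_j\in\mathcal G_k$ satisfying (6).

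It remains to prove that the $g_j$ are dense. The class $\{g_j\}$ on $[0,1]$ has VC dimension at most $k+1$. By (6), its limit laws under absolutely continuous distributions are among those of $\Phi$.

Let $f\in\mathcal G_k$ have exactly $k$ sign changes. Apply Lemma 3 to $\{g_j\}$ and to $2k$ short intervals, one on each side of each change. The resulting scheme is small, so it is a $k$-line. It thus has as many words without cuts as there are sign sequences of length $2k$ with at most $k$ changes.

By Lemma 3(iii), each of these words has at most $k$ changes in the natural order. So all such sequences occur, including that of $f$. A function $g_j$ realizing this sequence changes sign near each change of $f$, in the same direction, and nowhere else. Shrinking the intervals shows that $f$ is a limit of the $g_j$. The map $T$ is now constructed as in the proof of Theorem 2. ∎

## 4. Some illustrations

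For quadrants in the plane, the failure is already visible in schemes on one interval. If $F$ concentrates near the diagonal of the unit square, Lemma 2(i) shows that the limit law approaches Kolmogorov's. If $F$ concentrates near the other diagonal, it approaches Kuiper's. The order $k$ is not the same throughout the space.

Having the same order everywhere is not enough. Take three rays from a common point, and let $\mathcal C$ consist of the outer parts of the rays. For every continuous $F$ carried by two of the rays, the statistic has exactly Kolmogorov's distribution. If each ray has mass $1/3$, all variances are at most $2/9$, and the limit law has a lighter tail. This is the configuration without a separating interval in Step 3 of Proposition 3.

Consistent distribution free classes do exist in $\mathbb R^d$. Take for $T$ a measure isomorphism onto $[0,1]$, for instance the order along a space-filling curve. By Theorem 2, every class that is distribution free and distinguishes all absolutely continuous distributions has this form. By Proposition 1, for $d\ge2$ none of them is translation invariant. A distribution free supremum test that respects the geometry of $\mathbb R^d$ therefore cannot be based on a fixed class of sets. The constructions of [9, 10, 15, 16] avoid the obstruction by letting the sets or functions depend on $F$.

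Two questions remain open. We have not treated suprema over general fixed classes of functions, where further one-dimensional examples appear, such as $p$-variation norms. We have also not estimated the constant $\delta_h$.
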